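\documentclass[11pt, letterpaper]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\def\ge{\geqslant}
\def\le{\leqslant}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CD}{\mathcal D}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Regularity of nonnegative log Calabi--Yau varieties]{Regularity of nonnegative parts of\\ log Calabi--Yau varieties}
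\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,D)$ be a real log Calabi--Yau pair whose log canonical centers are normal and define a Whitney stratification with affine strata. We prove that if $X$ has a single positive torus chart, then its nonnegative part is a regular CW complex, homeomorphic to a closed ball, with one cell in each stratum. The theorem applies to Poisson varieties with finitely many torus leaves and to compactified cluster varieties. It contains the regularity theorems for partial flag varieties and for the wonderful compactification. The proof uses the minimal model program and a local Lefschetz theorem in place of positive atlases and shellability.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a normal real variety of dimension $d$, and let $\phi:T\dashrightarrow X$ be a birational map from a split torus. The invariant volume form of $T$ defines a rational form $\Omega$ on $X$. If $\Omega$ has no zeros, its polar divisor $D$ is anticanonical, and we call $(X,\phi)$ a \emph{log Calabi--Yau variety}. It is stratified by the log canonical centers of $(X,D)$. Its \emph{nonnegative part} $X_{\ge0}$ is the Hausdorff closure of $\phi(\BR_{>0}^d)$.

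The basic compact spaces of Lusztig's theory of total positivity \cite{L94} arise in this way. For a partial flag variety, the strata are the projected Richardson varieties \cite{KLS14}. For the wonderful compactification of an adjoint group, they are the intersections of opposite Borel orbits studied in \cite{HL11}.

Our aim is to show that the regularity of these spaces is an instance of a general theorem on log Calabi--Yau varieties.

For a closed stratum $Z$, write $\mathring Z$ for the complement of the smaller strata. We say that $X$ is \emph{tame} if every $Z$ is normal, every inclusion $\mathring Z\to Z$ is an affine morphism, and the $\mathring Z$ form a Whitney stratification. These conditions involve only the complex variety. We say that $\phi$ is \emph{positive} if it is defined on the nonnegative part of some projective toric variety and sends each open face into one open stratum. This holds, for instance, if $X\subseteq\BP^n$ is closed, $\phi$ is given by Laurent polynomials with nonnegative coefficients, and the strata are cut out by coordinates.

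\begin{theorem}\label{thm:main}
Let $(X,\phi)$ be a tame log Calabi--Yau variety, and suppose that $\phi$ is positive. Then $X_{\ge0}$ is a regular CW complex with cells $Z_{>0}=X_{\ge0}\cap\mathring Z$. More precisely, for every stratum $Z$:
\begin{enumerate}
\item $Z_{>0}$ is a connected component of $\mathring Z(\BR)$, and is semi-algebraically diffeomorphic to $\BR_{>0}^{\dim Z}$;
\item the closure of $Z_{>0}$ is $X_{\ge0}\cap Z$, and it is homeomorphic to a closed ball with interior $Z_{>0}$;
\item for every stratum $V\supsetneq Z$, the strata strictly between $Z$ and $V$ form the face poset of a regular CW sphere of dimension $\dim V-\dim Z-2$.
\end{enumerate}
\end{theorem}

Regularity in total positivity has been established one family at a time. Hersh \cite{Her14} proved the conjecture of Fomin and Shapiro \cite{FS00} on links in unipotent groups. Galashin, Karp, and Lam \cite{GKL22} treated partial flag varieties, and Bao and He \cite{BH24} treated their Kac--Moody analogues. He and Xie \cite{HX26} recently settled the wonderful compactification; see also \cite{EK26} for the fact that it is a ball.

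The results closest to Theorem \ref{thm:main} are the criteria in \cite[\S2]{GKL22} and \cite[\S3, \S5]{HX26}. They require an atlas compatible with positivity along every cell, together with a shelling of the face poset. In Theorem \ref{thm:main}, positivity is required of one parametrization of the top cell, and nothing is assumed about the poset. The other cells, their closure relations, and the sphericity of intervals are all conclusions. Tameness remains a hypothesis, and we show by examples that neither the normality nor the smoothness in it can be omitted.

We give two general applications. In the first, the Calabi--Yau and Whitney conditions come for free. A chart of a Poisson variety with an action of a torus $H$ is called \emph{compatible} if its coordinates are $H$-eigenfunctions and $\{t_i,t_j\}\in\BR\,t_it_j$.

\begin{theorem}\label{thm:poisson}
Let $X$ be a projective real variety with a Poisson structure preserved by a torus $H$. Suppose that $X$ has finitely many $H$-leaves, each affine with normal closure. If a compatible chart is positive for the stratification by $H$-leaves, then $X_{\ge0}$ is a regular CW complex, homeomorphic to a closed ball, with exactly one cell in each $H$-leaf.
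\end{theorem}

For matrices, the correspondence between totally nonnegative cells and torus leaves is due to Goodearl, Launois, and Lenagan \cite{GLL11}. We deduce from Theorem \ref{thm:poisson} the regularity theorems of \cite{GKL22} and \cite{HX26}. In the second application, it is positivity that comes for free.

\begin{theorem}\label{thm:cluster}
Let $U$ be an affine cluster variety whose theta functions form a basis of $\CO(U)$, and let $\phi$ be a cluster chart. Let $X$ be a normal projective real compactification of $U$ such that $D=X\setminus U$ is the support of an ample divisor and $\divi\Omega=-D$. Then $\phi$ is positive. Hence $X_{\ge0}$ is a regular CW ball whenever $X$ is tame, and in particular whenever $(X,D)$ is a simple normal crossing pair.
\end{theorem}

There are two ingredients in the proof of Theorem \ref{thm:main}. The first is birational. A positive chart presents $X_{\ge0}$ as the image of a polytope. We identify the union of the open faces over a given stratum, up to homotopy, with the dual complex of a divisor on a resolution. Using the minimal model program and the work of de Fernex, Koll\'ar, and Xu \cite{dFKX17}, we show that this complex is contractible. It follows that the interior of every link in $X_{\ge0}$ is contractible.

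This does not yet make the links balls, because a contractible manifold may have a boundary that is not simply connected. The second ingredient removes this obstruction by passing to complex points. The boundary of a real link is a retract of the boundary part of the corresponding complex link. By a local Lefschetz theorem, its fundamental group therefore injects into that of the whole complex link. This injection factors through the contractible real link, so the group is trivial.

We proceed as follows. Charts and strata are introduced in \S\ref{sec:charts}. The contractibility of dual complexes is proved in \S\ref{sec:dual} and applied to cells and links in \S\ref{sec:cells}. The Lefschetz theorem is in \S\ref{sec:lefschetz}, and Theorem \ref{thm:main} is proved in \S\ref{sec:regularity}. Theorems \ref{thm:poisson} and \ref{thm:cluster} are proved in \S\ref{sec:applications}, and \S\ref{sec:examples} contains examples.

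\section{Log Calabi--Yau varieties and positive charts}\label{sec:charts}

A \emph{real variety} is a geometrically irreducible quasi-projective variety over $\BR$. Subvarieties and singularities are considered over $\BC$. We use the terminology of \cite{KM98,Kol13}, including the abbreviations lc, klt, dlt, and snc.

\subsection{Toric varieties}
Let $T=\mathbb G_m^d$, $T_{>0}=\BR_{>0}^d$, and $\Omega_T=\bigwedge_i dt_i/t_i$. Every nonzero cocharacter $v$ defines a \emph{toric valuation}, by $v(\sum c_mt^m)=\min\{\langle m,v\rangle\mid c_m\ne0\}$. The form $\Omega_T$ has a pole along a divisor on a normal birational model of $T$ if and only if the valuation of that divisor is toric. The pole is then simple.

By a \emph{fan} we mean the fan $\Sigma$ of a smooth projective toric variety $Y\supseteq T$. For $\sigma\in\Sigma$, let $Y_\sigma$ be the corresponding orbit closure. It is the center on $Y$ of each cocharacter in the relative interior of $\sigma$.

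Let $P=P_\Sigma$ be the closure of $T_{>0}$ in $Y(\BR)$. The moment map identifies $P$ with a convex polytope. Its open faces $P_\sigma$ are the positive parts of the orbits, and $P_\sigma$ is Zariski dense in $Y_\sigma$.

\subsection{Charts and strata}
A \emph{chart} of a real variety $X$ is a birational map $\phi:T\dashrightarrow X$ defined over $\BR$. Let $\Omega$ be the rational form with $\phi^*\Omega=\Omega_T$.

\begin{definition}
We call $(X,\phi)$ a \emph{log Calabi--Yau variety} if $X$ is normal and $\divi\Omega=-D$ for an effective divisor $D$.
\end{definition}

In this case $D$ is reduced, $K_X+D\sim0$, and $(X,D)$ is lc. Its lc centers are the centers on $X$ of toric valuations. The \emph{strata} of $X$ are these lc centers and $X$ itself. An intersection of lc centers is a union of lc centers \cite[\S4.4]{Kol13}. So the \emph{open strata}
\[
\mathring Z=Z\setminus\bigcup_{Z'\subsetneq Z}Z'
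\]
partition $X$, and every stratum is a union of open strata.

\begin{definition}
A log Calabi--Yau variety is \emph{tame} if
\begin{enumerate}[label=(T\arabic*)]
\item every stratum $Z$ is normal;
\item every inclusion $\mathring Z\to Z$ is an affine morphism;
\item the open strata are smooth and form a Whitney stratification of $X(\BC)$.
\end{enumerate}
\end{definition}

Condition (T2) holds if $\mathring Z$ is affine, or if $Z\setminus\mathring Z$ is the support of an effective Cartier divisor. It implies that $Z\setminus\mathring Z$ has pure codimension one. Thus every stratum is reached from $X$ by a chain of strata, each a divisor in the previous one.

\subsection{Positivity}

\begin{definition}
Let $X$ be a real variety with a finite partition into locally closed subvarieties, called open strata. A real rational map $\phi:T\dashrightarrow X$ is \emph{positive} if there is a fan such that $\phi:Y\dashrightarrow X$ is defined at every point of $P$ and maps each $P_\sigma$ into a single open stratum. Such a fan is called \emph{adapted}.
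\end{definition}

A refinement of an adapted fan is adapted. For a positive chart, $X_{\ge0}=\phi(P)$ is compact. The next lemma is the toric construction of Postnikov, Speyer, and Williams \cite{PSW09}.

\begin{lemma}\label{lem:criterion}
Let $X\subseteq\BP^n$ be closed, and let $\phi=[f_0:\cdots:f_n]$, where the $f_i$ are Laurent polynomials with nonnegative coefficients. Suppose that the open stratum containing a point of $X$ is determined by the set of its nonzero coordinates. Then $\phi$ is positive.
\end{lemma}

\begin{proof}
Choose a fan refining the normal fan of the Newton polytope of $\sum f_i$. On each affine toric chart $\mathbb A^d\subseteq Y$, divide the $f_i$ by the monomial of the corresponding vertex. They become polynomials with nonnegative coefficients, and one of them has a positive constant term. So $\phi$ is defined on $\BR_{\ge0}^d$. On each open face, each of these polynomials is either zero or everywhere positive.
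\end{proof}

\subsection{Restriction to strata}

\begin{lemma}\label{lem:adjunction}
Let $(X,\phi)$ be a log Calabi--Yau variety and $Z$ a normal irreducible component of $D$. Then $Z$ is defined over $\BR$ and has a chart $\phi_Z$ with the following properties.
\begin{enumerate}
\item Its coordinates are restrictions of monomials in those of $\phi$, and its form is $\pm\Res_Z\Omega$.
\item $(Z,\phi_Z)$ is log Calabi--Yau, and its strata are the strata of $X$ contained in $Z$.
\item If $\phi$ is positive, then $\phi_Z$ is positive, and its nonnegative part lies in $X_{\ge0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The valuation of $Z$ is toric. Choose a fan containing its ray $\rho$, adapted if $\phi$ is positive. The local rings of $Y$ along $Y_\rho$ and of $X$ along $Z$ coincide. So $\phi$ restricts to a real birational map $\phi_Z:Y_\rho\dashrightarrow Z$. This gives (1).

For (2) we use adjunction \cite[\S4.1 and Corollary 4.42]{Kol13}. The divisor of $\Res_Z\Omega$ is $-\Diff_Z(D-Z)$, and the different is effective. Moreover, the lc centers of $(Z,\Diff_Z(D-Z))$ are the lc centers of $(X,D)$ properly contained in $Z$.

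Finally, (3) holds because the polytope of $Y_\rho$ is a facet of $P$.
\end{proof}

\begin{lemma}\label{lem:top}
If $(X,\phi)$ is tame and $\phi$ is positive, then $\phi$ maps $T_{>0}$ diffeomorphically onto $X_{>0}=X_{\ge0}\cap\mathring X$, and this set is a connected component of $\mathring X(\BR)$.
\end{lemma}

\begin{proof}
Let $O\subseteq T$ be the open set where $\phi$ is defined and takes values in $\mathring X$. By positivity, $T_{>0}\subseteq O$. The form $\Omega$ is regular on the smooth variety $\mathring X$, and its pullback has no zeros. So $\phi|_O$ is \'etale and birational, hence an open immersion.

The faces $P_\sigma$ with $\sigma\neq0$ map into lc centers. Therefore $\phi(T_{>0})=\phi(P)\cap\mathring X$, which is both open and closed in $\mathring X(\BR)$.
\end{proof}

\section{Contractibility of dual complexes}\label{sec:dual}

Let $(X,\phi)$ be a tame log Calabi--Yau variety with $\phi$ positive. For an adapted fan and a stratum $Z$, set
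\[
P(Z)=\{p\in P\mid\phi(p)\in\mathring Z\}.
\]
This is a locally closed union of open faces of $P$. The goal of this section is the following statement.

\begin{theorem}\label{thm:faces}
For every stratum $Z$, there is an adapted fan for which $P(Z)$ is contractible.
\end{theorem}

\subsection{Dual complexes and the minimal model program}
Let $(W,\Theta)$ be a quasi-projective complex dlt pair, and let $E$ be the part of $\Theta$ with coefficient $1$. The \emph{dual complex} $\CD(E)$ has one $k$-simplex for each irreducible component of an intersection of $k+1$ components of $E$. These components are the lc centers of $(W,\Theta)$. We use three results from \cite{dFKX17}.

\begin{enumerate}[label=(D\arabic*)]
\item \cite[Theorem 3]{dFKX17} If $g$ is a projective resolution of $W$ such that $\Supp g^{-1}(E)$ is an snc divisor, then $\CD(\Supp g^{-1}(E))$ is homotopy equivalent to $\CD(E)$.
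\item \cite[\S3]{dFKX17} Let $(W,\Theta)\dashrightarrow(W',\Theta')$ be the divisorial contraction or flip of a $(K_W+\Theta)$-negative extremal ray $R$. Then $(W',\Theta')$ is dlt. Its lc centers are the transforms of the lc centers of $(W,\Theta)$ not contained in the exceptional locus.
\item \cite[Theorem 19]{dFKX17} If, in (D2), some component of $E$ is positive on $R$, then $\CD(E)$ collapses to $\CD(E')$.
\end{enumerate}

\subsection{Test pairs}
Let $S$ be a normal affine complex variety, and let $Z\subseteq S$ be an irreducible closed subvariety of codimension at least $2$.

\begin{definition}
A \emph{test pair} for $(S,Z)$ consists of a projective resolution $q:W\to S$ and a $\BQ$-divisor $\Gamma$ on $W$ with snc support, such that
\begin{itemize}
\item $K_W+\Gamma\sim_\BQ0$, and no coefficient of $\Gamma$ equals $1$;
\item the components with negative coefficient are $q$-exceptional;
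\item there are components with coefficient $>1$, and each of them maps onto $Z$.
\end{itemize}
We write $E_\Gamma$ for the sum of the components with coefficient $>1$.
\end{definition}

The next two lemmas adapt the proof of \cite[Theorem 2]{dFKX17}. Together they give a local counterpart of Nakamura's theorem on log Fano pairs \cite{Nak19}.

\begin{lemma}\label{lem:independent}
The homotopy type of $\CD(E_\Gamma)$ does not depend on the test pair.
\end{lemma}

\begin{proof}
Let $E=E_\Gamma$. Define $\Theta$ from $\Gamma$ by lowering the coefficients $>1$ to $1$ and raising the negative coefficients to $0$. Then $(W,\Theta)$ is dlt, and
\begin{equation}\label{eq:class}
K_W+\Theta\sim_\BQ N-E^+,
\end{equation}
where $E^+$ is effective with support $E$, and $N$ is effective and exceptional. By the snc condition, $\Supp N$ contains no lc center of $(W,\Theta)$.

For small $\delta>0$, the pair $(W,\Theta+\delta(N-E^+))$ is klt, and its log canonical divisor is $\BQ$-linearly equivalent to $(1+\delta)(K_W+\Theta)$. Its boundary is big over $S$ because $q$ is birational. By \cite[Corollary 1.4.2]{BCHM10}, there is a $(K_W+\Theta)$-minimal model program over $S$ that terminates. By (D2), the properties stated around \eqref{eq:class} persist along it.

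Consider one step, with extremal ray $R$. If its exceptional locus contains no lc center, then $\CD(E)$ does not change, by (D2). Otherwise the exceptional locus contains a point outside $\Supp N$. Let $C$ be a contracted curve through this point. Then $N\cdot C\ge0$ and $(K_W+\Theta)\cdot C<0$, so $E^+\cdot C>0$. Hence a component of $E$ is positive on $R$, and (D3) applies.

Let $q':W'\to S$ be the final model. We have shown that $\CD(E')\simeq\CD(E)$, so in particular $E'\ne0$. The divisor $N'-E'^+$ is $q'$-nef and exceptional. By the negativity lemma \cite[Lemma 3.39]{KM98}, we have $N'=0$, and every fiber of $q'$ that meets $E'$ is contained in $E'$. Thus
\[
E'=q'^{-1}(Z)\quad\text{as sets}.
\]
Given two test pairs, choose a common projective resolution of their final models on which the preimage of $Z$ is an snc divisor. By (D1), both dual complexes are homotopy equivalent to the dual complex of this divisor.
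\end{proof}

The second lemma is the tie-breaking argument used to construct Koll\'ar components; compare \cite[Lemma 1]{Xu14}.

\begin{lemma}\label{lem:point}
Suppose that there is a klt pair $(S,B)$ with $B\ge0$ and $K_S+B\sim_\BQ0$. After replacing $S$ by an affine open subset meeting $Z$, there is a test pair with $E_\Gamma$ irreducible.
\end{lemma}

\begin{proof}
Choose a projective log resolution $q:W\to S$ of $(S,B)$ and of the ideal $I_Z$. Write $K_W+B_W=q^*(K_S+B)$ and $I_Z\CO_W=\CO_W(-F)$, with $F=\sum m_jF_j$. Since $q$ is the blow-up of an ideal, there is an effective divisor $J$ with $-J$ ample. After further blow-ups of smooth centers, and a corresponding change of $J$, we may assume that the supports of $B_W$, $F$, and $J$ together form an snc divisor. Shrink $S$ so that every $F_j$ maps onto $Z$.

Scale $J$ so that all coefficients of $B_W+J$ are $<1$, and let $b_j$ be the coefficient of $F_j$. By adding small positive multiples of the $F_j$ to $J$, we can make the numbers $(1-b_j)/m_j$ distinct. Choose a rational number $t$ that exceeds the smallest of them and is less than all the others.

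The divisor $-J-tF$ is ample. Let $M\sim_\BQ-J-tF$ be a general effective $\BQ$-divisor with coefficients $<1$. Then $\Gamma=B_W+J+tF+M$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm:faces}}
For a cone $\sigma$ of an adapted fan, let $c(\sigma)$ be the closure of the image of $Y_\sigma$. This is a stratum, and $\tau\subseteq\sigma$ implies $c(\sigma)\subseteq c(\tau)$. By positivity and the density of $P_\sigma$ in $Y_\sigma$, the whole face $P_\sigma$ maps into the open stratum of $c(\sigma)$. Therefore
\[
P(Z)=\bigsqcup_{\sigma\in\Sigma_Z}P_\sigma,\qquad\text{where }\Sigma_Z=\{\sigma\mid c(\sigma)=Z\}.
\]
If $Z=X$, then $\Sigma_Z$ consists of the zero cone. If $Z$ is a divisor, it consists of one ray. We may thus assume that $Z$ has codimension at least $2$.

\smallskip\noindent\emph{Step 1. The fan.}
Choose an affine open set $S\subseteq X_\BC$ such that $S\cap Z$ is a nonempty subset of $\mathring Z$. By (T2), $S\cap\mathring X=S\setminus D$ is affine. Let $u_0=1,u_1,\dots,u_k$ generate its coordinate ring, and let $h_1,\dots,h_l$ generate the ideal of $Z$ in $S$. Let $\mathfrak u$ and $\mathfrak h$ be the fractional ideal sheaves on $Y$ generated by these two lists.

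Write each of these functions as a ratio of Laurent polynomials. Choose an adapted fan refining the normal fans of all their Newton polytopes. Each function is then a monomial times a unit at each torus-fixed point. After a further refinement, $\mathfrak u$ and $\mathfrak h$ are each locally generated by one monomial on an open set $Y'\subseteq Y$ containing the fixed points. Note that $Y'$ contains the generic point of every $Y_\sigma$.

Let $K\subseteq\Sigma_Z$ consist of the cones all of whose rays lie in $\Sigma_Z$. It is the set of simplices of a simplicial complex. We claim that $P(Z)\simeq K$.

Linear retraction in the barycentric subdivision of $P$ shows that $P(Z)$ is homotopy equivalent to the order complex of $\Sigma_Z$. For $\sigma\in\Sigma_Z$, the monomial generating $\mathfrak h$ vanishes along $Y_\sigma$. Hence some ray of $\sigma$ lies in $\Sigma_Z$. Let $\sigma'$ be the face of $\sigma$ spanned by all such rays. Then $\sigma\mapsto\sigma'$ is an order-preserving retraction of $\Sigma_Z$ onto $K$ with $\sigma'\subseteq\sigma$. This proves the claim.

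\smallskip\noindent\emph{Step 2. A resolution.}
Let $\bar X$ be a projective closure of $X$. By Hironaka's theorem, there is a smooth projective variety mapping birationally to both $Y$ and $\bar X$, on which $\mathfrak u$ and $\mathfrak h$ become invertible and have snc support together with $\divi\Omega$. These conditions already hold on $Y$ near the fixed points. So we may take the map to $Y$ to be an isomorphism over a neighborhood of them. Let $q:W\to S$ be the part lying over $S$, and write
\[
\divi\Omega=A-\Delta,\qquad\mathfrak u\CO_W=\CO_W(G),\qquad\mathfrak h\CO_W=\CO_W(-F).
\]
Here $A$ and $\Delta$ are the zero and polar divisors of $\Omega$, and $G,F\ge0$.

Consider an irreducible component of an intersection of components of $\Delta$. The form $\Omega$ has a pole along the divisor obtained by blowing it up. So it is the center of a toric valuation, and hence the strict transform of some $Y_\sigma$. This strict transform meets $W$ exactly when $c(\sigma)$ meets $S$.

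Let $E$ be the sum of the components of $\Delta$ that lie in $\Supp F$. Since $S$ meets no stratum properly contained in $Z$, each component of $E$ maps onto $S\cap Z$, and
\[
\CD(E)=K.
\]
This remains true if we restrict to a smaller open set $S$ meeting $Z$.

\smallskip\noindent\emph{Step 3. A test pair.}
Every component of $\Delta$ lies in $\Supp G$. Indeed, if all the $u_i$ are regular along a divisor, then its generic point maps into $\mathring X$. The components of $G$ not in $\Delta$ are exceptional, because they map into $D$, whose strict transform lies in $\Delta$. The divisor $A$ is exceptional because $\Omega$ has no zeros on $X$.

Let $u$ and $h$ be general linear combinations of the $u_i$ and of the $h_j$. By Bertini's theorem, $\divi u=M_1-G$ and $\divi h=M_2+F$, where $M_1,M_2$ are smooth and have simple normal crossings with each other and with the previous divisors. Choose $n>0$ such that $nF-G$ has positive coefficients along $E$. For small rational $\epsilon>0$, put
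\[
\Gamma_0=\Delta-A+\epsilon\divi u,\qquad\Gamma=\Gamma_0+\epsilon n\divi h.
\]
Both $K_W+\Gamma_0$ and $K_W+\Gamma$ are $\BQ$-linearly trivial, and the negative parts of $\Gamma_0$ and $\Gamma$ are exceptional.

All coefficients of $\Gamma_0$ are $<1$. So $B=q_*\Gamma_0$ satisfies the hypothesis of Lemma \ref{lem:point}. The coefficients of $\Gamma$ are $>1$ along $E$ and $<1$ elsewhere. So $(W,\Gamma)$ is a test pair with $E_\Gamma=E$. By Lemmas \ref{lem:independent} and \ref{lem:point}, $K=\CD(E)$ is homotopy equivalent to a point.\qed

\section{Cells and their links}\label{sec:cells}

In this section and in \S\ref{sec:regularity}, $(X,\phi)$ is a tame log Calabi--Yau variety with $\phi$ positive. By repeated use of Lemma \ref{lem:adjunction}, every stratum $Z$ has a positive chart $\phi_Z$ that makes it a tame log Calabi--Yau variety. Put $Z_{>0}=X_{\ge0}\cap\mathring Z$ and $Z_{\ge0}=X_{\ge0}\cap Z$.

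\subsection{The cell decomposition}

\begin{proposition}\label{prop:cells}
For every stratum $Z$, the set $Z_{>0}$ is a connected component of $\mathring Z(\BR)$, and $\phi_Z$ maps $\BR_{>0}^{\dim Z}$ diffeomorphically onto it. Its closure is $Z_{\ge0}$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:adjunction} and \ref{lem:top}, $\phi_Z$ maps $\BR_{>0}^{\dim Z}$ diffeomorphically onto a component of $\mathring Z(\BR)$ contained in $Z_{>0}$. By Theorem \ref{thm:faces}, $Z_{>0}=\phi(P(Z))$ is connected. So it equals this component.

Now apply the same statement to $(Z,\phi_Z)$ and a stratum $Z'\subseteq Z$. It shows that $\overline{Z_{>0}}\cap\mathring Z'$ is a component of $\mathring Z'(\BR)$. This component lies in $Z'_{>0}$, and hence equals it.
\end{proof}

\subsection{Links}\label{sec:links}
The Whitney conditions pass from complex points to real points. By Proposition \ref{prop:cells}, the cells form a Whitney stratification of $X_{\ge0}$.

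Fix $x\in Z_{>0}$. Embed a real affine neighborhood of $x$ in $X$ as a closed subvariety of $\mathbb A^n$, with $x=0$. Let $\mathcal N$ be a linear subspace defined over $\BR$ and complementary to the tangent space of $Z$. For small $\epsilon>0$, the \emph{link} of $Z_{>0}$ is
\[
L(Z)=X_{\ge0}\cap\mathcal N\cap\{|z|=\epsilon\}.
\]
For a stratum $V\supsetneq Z$, put $L(Z,V)=L(Z)\cap V$ and $\mathring L(Z,V)=L(Z)\cap\mathring V$. The latter is a manifold of dimension $\dim V-\dim Z-1$.

We recall the following consequences of Thom's first isotopy lemma; see \cite{Mat12} and \cite[Part I, Chapter 1]{GM88}. All homeomorphisms respect strata, and $\cone$ denotes the open cone.

\begin{enumerate}[label=(W\arabic*)]
\item Up to homeomorphism, $L(Z)$ is independent of all choices. Each point of $Z_{>0}$ has a neighborhood in $X_{\ge0}$ homeomorphic to $\BR^{\dim Z}\times\cone L(Z)$.
\item Each point of $\mathring L(Z,V)$ has a neighborhood in $L(Z)$ homeomorphic to $\BR^{\dim V-\dim Z-1}\times\cone L(V)$.
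\item The cell $Z_{>0}$ has an open tubular neighborhood $O$ in $X_{\ge0}$ such that $O\setminus Z_{>0}$ is a locally trivial bundle over $Z_{>0}\times(0,1)$ with fiber $L(Z)$. By shrinking the radius, one obtains a basis of open neighborhoods $O'\subseteq O$ of $Z_{>0}$ such that $O'\to O$ is a homotopy equivalence on each stratum.
\end{enumerate}

\begin{proposition}\label{prop:openlink}
For all strata $Z\subsetneq V$, the space $\mathring L(Z,V)$ is contractible.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:cells}, we may replace $(X,\phi)$ by $(V,\phi_V)$ and assume $V=X$. Choose the fan from Theorem \ref{thm:faces}, and let $f:P\to X_{\ge0}$ be the restriction of $\phi$.

For any open set $O'\subseteq X_{\ge0}$, the preimage $f^{-1}(O')$ is a manifold with boundary. By Lemma \ref{lem:top}, $f$ identifies its interior with $O'\cap X_{>0}$. The inclusion of the interior is a homotopy equivalence. Since $Z_{>0}$ is contractible, (W3) gives
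\[
f^{-1}(O)\simeq O\cap X_{>0}\simeq\mathring L(Z,X).
\]
It also shows that $f^{-1}(O')\to f^{-1}(O)$ is a homotopy equivalence for every $O'$ in the basis of (W3).

View $P$ as a convex polytope. The set $P(Z)=f^{-1}(Z_{>0})$ is locally compact and locally contractible. So there is a retraction $r$ from a neighborhood onto it. Let $Q$ be the set of points $p$ in this neighborhood such that the segment from $p$ to $r(p)$ lies in $f^{-1}(O)$. Then $Q$ is a neighborhood of $P(Z)$. The inclusion $Q\to f^{-1}(O)$ is null-homotopic, because $P(Z)$ is contractible.

Since $f$ is a closed map, some $O'$ in the basis satisfies $f^{-1}(O')\subseteq Q$. The homotopy equivalence $f^{-1}(O')\to f^{-1}(O)$ is therefore null-homotopic, and $f^{-1}(O)$ is contractible.
\end{proof}

\section{A local Lefschetz theorem}\label{sec:lefschetz}

When the subvariety is defined by one equation, results of the following type go back to Milnor \cite[\S5]{Mil68} and Hamm \cite{Ham71}. Their Morse-theoretic argument works for any affine complement, and we include it.

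\begin{proposition}\label{prop:lefschetz}
Let $0\in S_\partial\subseteq S\subseteq\BC^n$ be closed algebraic sets. Suppose that $\mathring S=S\setminus S_\partial$ is affine, and is smooth of pure dimension $c$ near $0$. For small $\epsilon>0$, let $\Lambda$ and $\Lambda_\partial$ be the intersections of $S$ and $S_\partial$ with the sphere of radius $\epsilon$. Then, up to homotopy, $\Lambda$ is obtained from $\Lambda_\partial$ by attaching cells of dimension at least $c-1$. In particular, if $c\ge4$, then $\pi_1(\Lambda_\partial,y)\to\pi_1(\Lambda,y)$ is an isomorphism for every $y\in\Lambda_\partial$.
\end{proposition}

\begin{proof}
Choose a closed embedding $u:\mathring S\to\BC^m$, and put $\psi=|u|^2$ and $\varrho=|z|^2$. Both functions are semi-algebraic, and both are strictly plurisubharmonic on the smooth part of $\mathring S$. Moreover, $\psi$ tends to infinity at $S_\partial$.

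We claim that no point of $\mathring S$ near $0$ satisfies $d\psi=\lambda\,d\varrho$ with $\lambda\ge0$. Otherwise the curve selection lemma gives a semi-algebraic arc $\gamma(s)$ of such points, tending to $0$ as $s\to0^+$. Along it $\psi\to\infty$ and $\varrho\to0$. So $(\psi\circ\gamma)'<0<(\varrho\circ\gamma)'$ for small $s$, which is a contradiction.

For small $\epsilon$, the set $\mathring\Lambda=\Lambda\setminus\Lambda_\partial$ is a smooth real hypersurface in $\mathring S$, and $\psi$ is proper on it. At a critical point of $\psi|_{\mathring\Lambda}$ we have $d\psi=\lambda\,d\varrho$ with $\lambda<0$. The Hessian there is the restriction of the Hessian $\beta$ of $\psi-\lambda\varrho$ on $\mathring S$. This function is strictly plurisubharmonic, so $\beta(v)+\beta(iv)>0$ for $v\ne0$. Hence $\beta$ is positive definite on a real subspace of dimension $c$. It follows that the Hessian of $-\psi|_{\mathring\Lambda}$ has at least $c-1$ negative eigenvalues at every critical point.

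The function $1/(1+\psi)$ extends by zero to a continuous semi-algebraic function on $\Lambda$. By triangulability of semi-algebraic functions, $\Lambda_R=\Lambda_\partial\cup\{\psi\ge R\}$ deformation retracts onto $\Lambda_\partial$ for large $R$. We take $R$ to be a regular value. Perturb $-\psi$ to a Morse function on the compact manifold $\{\psi\le R\}$, keeping it fixed near the boundary. A small perturbation preserves the bound on the index. Thus $\Lambda$ is obtained from $\Lambda_R$ by attaching cells of dimension at least $c-1$.
\end{proof}

\section{The regularity theorem}\label{sec:regularity}

\subsection{A topological criterion}
As in \cite{GKL22,BH24,HX26}, we use the generalized Poincar\'e conjecture.

\begin{theorem}\label{thm:poincare}
Let $M$ be a compact contractible topological $n$-manifold with boundary. If $n\ge4$, assume that $\partial M$ is simply connected. Then $M$ is homeomorphic to a closed ball.
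\end{theorem}

This is classical for $n\le2$. For $n\ge3$, the boundary is a simply connected homology sphere, and hence a sphere. Attaching a ball along it gives a homotopy sphere, and hence again a sphere. The claim then follows from Brown's collar and Schoenflies theorems.

\subsection{Links are balls}

\begin{proposition}\label{prop:link}
For all strata $Z\subsetneq V$, the link $L(Z,V)$ is a closed ball with interior $\mathring L(Z,V)$.
\end{proposition}

\begin{proof}
Write $L=L(Z,V)$, and use induction on $c=\dim V-\dim Z$. For every stratum $V'$ strictly between $Z$ and $V$, both $L(Z,V')$ and $L(V',V)$ are balls with the stated interiors. By (W2), $L$ is therefore a compact topological manifold of dimension $c-1$, with boundary
\[
\partial L=\bigsqcup_{Z\subsetneq V'\subsetneq V}\mathring L(Z,V').
\]
It is contractible by Proposition \ref{prop:openlink}. By Theorem \ref{thm:poincare}, it remains to show that $\partial L$ is simply connected when $c\ge5$. It is connected, being a homology sphere.

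With the notation of \S\ref{sec:links}, put $S=V(\BC)\cap\mathcal N(\BC)$ and $S_\partial=S\setminus\mathring V$. The complement $\mathring S$ is affine by (T2). By (T3), $\mathcal N$ is transverse to $\mathring V$ near $x$, so $\mathring S$ is smooth of dimension $c$ there. Define $\Lambda$ and $\Lambda_\partial$ as in Proposition \ref{prop:lefschetz}, using the same $\epsilon$ as for $L$. Then $L\subseteq\Lambda$ and $\partial L\subseteq\Lambda_\partial$.

We construct a retraction $\Lambda_\partial\to\partial L$. Triangulate $\Lambda_\partial$ so that $\partial L$ is a subcomplex and each open simplex $\tau$ lies in one open stratum $\mathring V_\tau$. Since $\epsilon$ is small, $Z\subsetneq V_\tau\subsetneq V$. If $\tau'$ is a face of $\tau$, then $V_{\tau'}\subseteq V_\tau$. We require that the closure of $\tau$ be mapped into $L(Z,V_\tau)$. The identity of $\partial L$ satisfies this requirement. It extends over the remaining simplices, in order of dimension, because each $L(Z,V_\tau)$ is contractible.

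Hence $\pi_1(\partial L)\to\pi_1(\Lambda_\partial)$ is injective. By Proposition \ref{prop:lefschetz}, so is $\pi_1(\partial L)\to\pi_1(\Lambda)$. This last map factors through $\pi_1(L)=1$. Thus $\pi_1(\partial L)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Part (1) and the closure relations are Proposition \ref{prop:cells}.

Let $V$ be a stratum of dimension $n$. By (W1) and Proposition \ref{prop:link}, $V_{\ge0}$ is a compact topological manifold with interior $V_{>0}\cong\BR^n$. So it is contractible. For $n\ge3$, the space $\BR^n$ is simply connected at infinity, and a collar shows that the boundary of $V_{\ge0}$ is simply connected. By Theorem \ref{thm:poincare}, $V_{\ge0}$ is a closed ball. This proves (2) and the regularity of $X_{\ge0}$.

For (3), Proposition \ref{prop:link} shows that the sphere $\partial L(Z,V)$ is a regular CW complex with closed cells $L(Z,V')$, where $Z\subsetneq V'\subsetneq V$.\qed

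\begin{corollary}
If $X$ is also projective, then $(X,X_{\ge0})$ is a positive geometry in the sense of \cite{ABL17}, with canonical form $\Omega$. It is normal and simplex-like in the sense of \cite{Lam22}.
\end{corollary}

\begin{proof}
The faces are the pairs $(Z,Z_{\ge0})$. Orient $Z_{>0}$ by the form of $\phi_Z$. By Lemma \ref{lem:adjunction}, these forms satisfy the residue recursion, with the signs given by the boundary orientations, and they equal $\pm1$ at the vertices. They are unique because $-K_Z$ is effective and nonzero when $\dim Z>0$, so that $Z$ has no nonzero top form without poles.
\end{proof}

\section{Poisson varieties and cluster varieties}\label{sec:applications}

\subsection{Torus leaves}
Let a torus $H$ act on a real variety $X$ and preserve a Poisson structure $\pi$. Let $\mathcal V$ be the collection of the local Hamiltonian vector fields and the vector fields of the $H$-action. We say that $X$ has \emph{finitely many $H$-leaves} if $X(\BC)$ is a finite disjoint union of smooth irreducible locally closed subvarieties whose tangent spaces are everywhere spanned by $\mathcal V$. These subvarieties are the $H$-leaves.

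The local flows of $\mathcal V$ preserve the leaves and are transitive on each. So the closure of a leaf is a union of leaves, and is an $H$-stable Poisson subvariety. The polyvector $\eta$ in the following proof is the Poisson Pfaffian of \cite[\S2]{LM17}.

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Let $\phi$ be a compatible chart, and let $2r$ be the generic rank of $\pi$. In the frame $t_i\partial/\partial t_i$, both $\pi$ and the vector fields of $H$ have constant coefficients. Since there is an open leaf, we can choose vector fields $\xi_j$ of $H$ such that
\[
\eta=\pi^r\wedge\xi_1\wedge\cdots\wedge\xi_{d-2r}
\]
is a nonzero constant multiple of $\Omega^{-1}$. The polyvector $\eta$ is regular on the smooth locus of $X$. So $\Omega$ has no zeros, and $(X,\phi)$ is log Calabi--Yau.

The bracket of a Hamiltonian field with $\xi_j$ is Hamiltonian, and the wedge product of a Hamiltonian field with $\pi^r$ is zero. Hence $\eta$ is invariant under $\mathcal V$, and has no zeros on the open leaf. The complement of this affine leaf is a divisor. Both $\pi$ and the $\xi_j$ are tangent to it, so $\eta$ vanishes along it. Thus $D$ is the complement of the open leaf.

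We show by induction on $d$ that the strata of $(X,\phi)$ are the closures of the leaves. The open leaf is smooth, so every lc center lies in a component $Z$ of $D$. This component is the closure of a leaf, and so is normal. The chart $\phi_Z$ is compatible by Lemma \ref{lem:adjunction}(1). The claim now follows from Lemma \ref{lem:adjunction}(2) and the inductive hypothesis for $Z$.

Conditions (T1) and (T2) hold by assumption. The Whitney conditions hold at general points of each leaf, and they are invariant under local analytic automorphisms that preserve the leaves. By transitivity they hold everywhere. So $X$ is tame, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Theta functions}
Let $U$ be as in Theorem \ref{thm:cluster}, with theta basis $\{\vartheta_m\}$. We use two properties of this basis.
\begin{itemize}
\item In a cluster chart, each $\vartheta_m$ is a Laurent polynomial with nonnegative coefficients \cite[Theorem 0.3]{GHKK18}.
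\item For every toric valuation $v$, we have $v(\sum c_m\vartheta_m)=\min\{v(\vartheta_m)\mid c_m\ne0\}$ \cite[Theorem 1.1(1)]{CMMM25}.
\end{itemize}
By the second, any subspace of $\CO(U)$ defined by lower bounds on toric valuations is spanned by theta functions.

\begin{proof}[Proof of Theorem \ref{thm:cluster}]
Let $A$ be a very ample divisor supported on $D$. After passing to a multiple, every stratum is cut out by sections of $\CO(A)$. The space $H^0(X,\CO(A))\subseteq\CO(U)$ is defined by lower bounds on the valuations of the components of $D$, which are toric. So it has a basis of theta functions. Use this basis to embed $X$ in projective space.

Let $Z$ be the center of a toric valuation $v$, and let $s_0$ be a section that does not vanish identically on $Z$. A section $s$ vanishes on $Z$ if and only if $v(s)>v(s_0)$. Hence $Z$ is cut out by a subset of the coordinates. By Lemma \ref{lem:criterion}, $\phi$ is positive.

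Finally, suppose that $(X,D)$ is snc. Then the strata are the components of the intersections of components of $D$, and $X$ is tame.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Partial flag varieties}\label{sec:flags}
Let $G$ be a split real semisimple group of adjoint type. Fix a pinning, with Borel subgroups $B^\pm$, maximal torus $H$, root subgroups $x_i,y_i$, and Chevalley generators $e_i,f_i$. For a dominant weight $\mu$, let $v_\mu\in V_\mu$ be a highest weight vector and $v_\mu^*$ the corresponding coordinate. The functions
\begin{equation}\label{eq:coefficients}
g\longmapsto\langle v_\mu^*,\,e_{i_1}\cdots e_{i_k}\,g\,f_{j_1}\cdots f_{j_l}v_\mu\rangle
\end{equation}
on the simply connected cover are weight vectors for both torus actions, and they span the matrix coefficients of $V_\mu$.

On any product of elements $x_i(a)$ and $y_i(a)$, these functions are polynomials in the parameters with nonnegative coefficients. In simply laced type, this follows from the positivity of the canonical basis \cite[\S3]{L94}. The other types follow by folding, since each $e_i$ or $f_i$ is then a sum of Chevalley generators of a simply laced Lie algebra.

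Let $P_J\supseteq B^+$ be a parabolic subgroup, and let $(i_1,\dots,i_d)$ be a reduced word for the longest minimal coset representative. Lusztig's chart of $G/P_J$ is
\[
\phi(t)=y_{i_1}(t_1)\cdots y_{i_d}(t_d)P_J.
\]
The $H$-leaves of the standard Poisson structure are the open projected Richardson varieties \cite{GY09}. They are affine, and their closures are normal \cite{KLS14}. The chart is compatible, because factorization parameters satisfy $\{t_i,t_j\}\in\BR\,t_it_j$ \cite{KZ02}.

To check positivity, lift $\phi$ to $G/B^+$. Embed $G/B^+$ by the functions \eqref{eq:coefficients} with $\mu$ regular and $l=0$. The nonzero coordinates of a point determine its two limits under a generic dominant cocharacter, and hence its open Richardson variety. So the lift is positive by Lemma \ref{lem:criterion}.

Each totally nonnegative cell of $G/B^+$ projects into a single leaf of $G/P_J$. One sees this by deleting the final factors, which lie in $P_J$, from a suitable parametrization of \cite[Theorem 11.3]{MR04}. Hence $\phi$ is positive, and Theorem \ref{thm:poisson} recovers the regularity theorem of \cite{GKL22}.

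\subsection{The wonderful compactification}
Let $\overline G$ be the wonderful compactification of $G$. We use the notation $z_J$, $[J;x,y]_\pm$, $W^J$, and $w_{J,0}$ of \cite[\S1]{HX26}.

The standard Poisson structure of $G$ extends to $\overline G$. Its $H\times H$-leaves are the nonempty intersections $[J;x,y]_+\cap[J;v,w]_-$; see \cite{LY08} and the introduction of \cite{HL11}. They are affine, being intersections of orbits of solvable groups. By the Bruhat atlas of \cite[\S2]{HX26}, their closures are locally isomorphic to Kac--Moody Richardson varieties, which are normal \cite{KS14}. We do not use the positivity of this atlas.

For a reduced word $(i_1,\dots,i_N)$ of the longest element, consider the chart
\[
(a,h,b)\longmapsto y_{i_1}(a_1)\cdots y_{i_N}(a_N)\,h\,x_{i_1}(b_1)\cdots x_{i_N}(b_N),\qquad h\in H.
\]
It is compatible by \cite{KZ02}. We check that it is positive.

Let $\lambda$ be a sufficiently large regular dominant weight in the root lattice. The sections of the corresponding line bundle on $\overline G$ are spanned by the matrix coefficients of the $V_\mu$ with $\mu\le\lambda$ \cite{DP83}. Embed $\overline G$ by a basis consisting of functions \eqref{eq:coefficients}. The space of sections is a multiplicity-free $G\times G$-module, so every $G\times G$-orbit closure is cut out by coordinates. Thus the nonzero coordinates of a point determine $J$. They also determine its limits under a generic cocharacter of $H\times H$, because the fixed points have distinct weights.

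Take the cocharacter $(\nu_1,\nu_2)$ with both entries regular dominant and $\nu_1$ much larger than $\nu_2$. For $x\in W^J$ and any $y$, the cocharacter $x^{-1}\nu_1-y^{-1}\nu_2$ is positive on the simple roots in $J$. It follows that the points of $[J;x,y]_+$ tend to $(xw_{J,0},yw_{J,0})\cdot z_\emptyset$ at $0$, and the points of $[J;v,w]_-$ tend to $(v,w)\cdot z_\emptyset$ at $\infty$; compare \cite{BL87}. So $J$ and the two limits determine the leaf. Lemma \ref{lem:criterion} and Theorem \ref{thm:poisson} now recover the regularity theorem of \cite{HX26}.

\subsection{Configurations of points}
The next family needs Theorem \ref{thm:main} itself. Let $H$ be the diagonal torus of $PGL_n$, acting on $\Gr(k,n)$. Choose a generic rational point $\chi$ in the interior of the hypersimplex. The GIT quotient $M_\chi$ is the moduli space of $n$ points in $\BP^{k-1}$ with weights $\chi$.

\begin{corollary}
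The closure of the image of $\Gr(k,n)_{>0}$ in $M_\chi(\BR)$ is a regular CW ball. It has one cell for each positroid variety that meets the stable locus.
\end{corollary}

\begin{proof}
Since $\chi$ is generic, semistable points are stable. Their matroids are connected, so their stabilizers are trivial. Hence the stable locus is a Zariski locally trivial $H$-bundle over $M_\chi$.

The torus $H$ acts on Lusztig's chart by translations, so we obtain a chart $T/H\dashrightarrow M_\chi$. In a local trivialization, $\Omega$ is the product of the form of this chart and the invariant form of $H$. By \S\ref{sec:flags} and the proof of Theorem \ref{thm:poisson}, $\Gr(k,n)$ is a tame log Calabi--Yau variety whose strata are the positroid varieties. So $M_\chi$ is tame log Calabi--Yau, and its strata are the quotients of their stable parts.

For sufficiently divisible $m$, embed $M_\chi$ by the Pl\"ucker monomials of degree $m$ and weight $m\chi$. At a stable point, $\chi$ is interior to the matroid polytope. So every nonzero Pl\"ucker coordinate divides one of these monomials that is nonzero at the point. The nonzero coordinates therefore determine the matroid, and hence the stratum. Now apply Lemma \ref{lem:criterion} and Theorem \ref{thm:main}.
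\end{proof}

\subsection{Two surfaces that are not tame}

\begin{example}
Let $X=\BP^2$, with the chart
\[
s=\frac{t_1-1}{t_1+1},\qquad x=(1-s^2)\frac{t_2}{1+t_2},\qquad y=sx.
\]
Then $\Omega=2\,dy\wedge dx/(x^2-y^2-x^3)$, so $D$ is a nodal cubic. The chart is positive: three sides of the square in $\BP^1\times\BP^1$ go to the node, and the fourth goes to the real loop. Conditions (T2) and (T3) hold, but $D$ is not normal. The closed $1$-cell is a circle, so the complex is not regular.
\end{example}

\begin{example}
Let $C\subseteq\BP^2$ be a smooth real conic whose real locus is an oval inside the open positive triangle. It meets each coordinate line in two conjugate points. Blow up these six points. The strict transform of $C$ is a $(-2)$-curve disjoint from the strict transforms of the lines. Contract it to obtain $X$.

With the standard chart, $X$ is log Calabi--Yau and the chart is positive. Conditions (T1) and (T2) hold, but $\mathring X$ has a node. Here $X_{\ge0}$ is a disc with a $2$-sphere attached at an interior point, so it is not even contractible.
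\end{example}

\end{document}
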